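\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algorithmic,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cT}{\mathcal T}

\title{A Drifting Objective Method for Exact Local Minimization\\
in Nonconvex Sparse Constrained Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Existing methods for nonconvex sparse constrained optimization reach an
$\eps$-KKT point in $\mathrm{poly}(1/\eps)$ steps. Such a point may be far from
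every local minimizer, and the exact versions of closely related problems are
intractable in the worst case. We show that exact local minimization is
possible for typical data. Suppose that the linear term of a smooth, possibly
nonconvex objective contains a small random perturbation, which the algorithm
neither chooses nor observes separately. For SCAD, MCP and the other standard
sparsity constraints, our method identifies the support of a strict local
minimizer in quasi-polynomial time. It then computes that minimizer to accuracy
$\eps$ in $O(\log\log(1/\eps))$ further steps. The time is polynomial for smooth
unconstrained problems. The method lets the objective drift along a random walk
that ends at the given instance. It also finds, in polynomial time, an exactly
swap-optimal subset in the Gaussian linear model. Finally, it gives a smoothed
polynomial-time algorithm for every binary local search problem with a linear
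objective. To our knowledge, this was open even for local Max-Cut on general
graphs.
\end{abstract}

\section{Introduction}
Sparse learning seeks a good fit that uses few of the $d$ available features:
\begin{equation}\label{l0}
\min\ \psi(x)\quad\text{subject to}\quad \norm{x}_0\le k,\ x\in\R^d.
\end{equation}
Solving \eqref{l0} globally is intractable \cite{nat}. Under the small-set
expansion hypothesis, this remains so for bounded condition numbers and a
moderately enlarged support \cite{lmw}. The $\ell_1$ relaxation is tractable but
shrinks large coefficients, which led to concave penalties $g$ such as SCAD
\cite{fan} and MCP \cite{zhang}. Boob, Deng, Lan and Wang \cite{bdlw} placed such
a penalty in the constraint,
\begin{equation}\label{model}
\min\ \psi(x)\quad\text{subject to}\quad g(x)\le\eta,\ x\in\R^d.
\end{equation}
For smooth $\psi$, their level-constrained proximal point method reaches an
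$\eps$-KKT point in $O(1/\eps)$ gradient steps. Later results on nonconvex
function constraints, such as \cite{bdl}, also give approximate stationarity at a
cost polynomial in $1/\eps$.

One would like more. The statistical case for concave penalties concerns exact
local minimizers and their supports \cite{fan,zhang}. A KKT point can be a saddle,
and an approximate one need not be near any exact one. Worst-case analysis offers
little hope of closing this gap. Computing a KKT point of a box-constrained
quadratic program is CLS-complete \cite{fghs}, and high-accuracy stationarity is
also hard without constraints \cite{hz}. Finding a local minimizer of a quadratic
over a polytope is NP-hard \cite{az}, and finding a locally maximum cut is
PLS-complete \cite{sy}.

Real data, however, contain noise. We therefore ask \emph{whether an exact local
minimizer can be computed efficiently when an arbitrary instance is slightly
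perturbed at random}. This is the smoothed analysis of Spielman and Teng
\cite{st}, with only the linear term perturbed.

\medskip\noindent{\bf Our contributions}\hspace{1em}
We give one algorithm that answers the question in the four settings of
Table~\ref{tab}. For \eqref{model}, it finds the support and signs of a strict
local minimizer after a number of operations that is quasi-polynomial in the
problem parameters and \emph{independent of $\eps$}. From there Newton's method
converges quadratically. We assume no restricted convexity, error bound, strict
saddle property or strict complementarity. In the other three settings the cost
is polynomial.

\begin{table}[h]
\centering\small
\caption{Guarantees for randomly perturbed instances. $K$ bounds the dimension,
the regularity constants and the inverse noise level. The first two results are
followed by $O(\log\log(1/\eps))$ Newton steps.}\label{tab}
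\begin{tabular}{lll}
\toprule
Problem & Earlier guarantee & This paper\\
\midrule
Model \eqref{model} & $\eps$-KKT point, $\mathrm{poly}(1/\eps)$ \cite{bdlw}
 & strict local minimizer, $K^{O(\log d)}$\\
Smooth, unconstrained & $\eps$-second-order point, $\mathrm{poly}(1/\eps)$ \cite{np}
 & strict local minimizer, $K^{O(1)}$\\
Best subset selection & finite termination \cite{hm}
 & exact swap optimum, polynomial\\
Max-Cut, any graph & local optimum, quasi-polynomial \cite{er,cgvyz}
 & local optimum, polynomial\\
\bottomrule
\end{tabular}
\end{table}

The algorithm adds a little noise of its own to the linear term and removes it
gradually along a random walk. Throughout, it keeps the best point it has seen.
A fixed point gains nothing from a step of the walk on average. But if two distant
points have nearly equal values, the option of choosing between them after the
step has a large expected value. The total decrease of the objective is bounded,
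so such near ties are rare. Hence, at a typical time, the current point is clearly
better than every distant competitor that the algorithm can find. The walk is
generated so that the given instance occurs at a typical time.

Our results have limits. We do not obtain a polynomial bound for \eqref{model}
in general, and we do not treat nonsmooth or stochastic $\psi$. The minimizers
are local and belong to the perturbed instance. Costs are counted in exact real
arithmetic.

\medskip\noindent{\bf Related work}\hspace{1em}
It is classical that almost every linear perturbation makes minimizers
nondegenerate \cite{sr,dil}. Random perturbations also let descent methods avoid
strict saddles \cite{jin,dd}. The first fact is qualitative. The second gives
asymptotic convergence or $\mathrm{poly}(1/\eps)$ bounds, unless quantitative
nondegeneracy is assumed. A union bound cannot supply this nondegeneracy, since
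there may be exponentially many critical points. Under restricted strong convexity
all stationary points are statistically accurate \cite{lw}, but we make no such
assumption. Swap optimality for \eqref{l0} is studied in \cite{be,hm}.

In combinatorial optimization, approximate local optima can be found in time
polynomial in $1/\eps$ \cite{ops}. For exact ones, smoothed analysis has
concentrated on plain local search. For Max-Cut this takes polynomial time on
graphs of logarithmic degree \cite{et} and on complete graphs \cite{abpw}, and
quasi-polynomial time in general \cite{er,cgvyz}. See \cite{bkm,ggm} for games and
other problems. With three flips per move it can take superpolynomial time
\cite{ms}. Several of these upper bounds allow arbitrary bounded densities and
arbitrary pivot rules. We use a different algorithm, and we need a perturbation
law that is stable under small shifts, as Gaussian and uniform noise are.

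Two earlier ideas are close to ours. Beier and V\"ocking \cite{bv} showed that
random coefficients separate the \emph{global} optimum from its competitors.
Devroye, Lugosi and Neu \cite{dln} showed that a leader perturbed by a random walk
rarely changes. Theorem~\ref{thm:drift} is a separation statement for the points
that an algorithm discovers adaptively. Our inner solver uses the convex
surrogate, the projection routine and the multiplier bound of \cite{bdlw}.

\medskip\noindent{\bf Structure of the paper}\hspace{1em}
Section~\ref{sec:setup} states the assumptions. Section~\ref{sec:alg} gives the
algorithm and the results for \eqref{model}, and Section~\ref{sec:discrete} treats
the discrete problems. All proofs are in the appendix.

\section{Problem setup}\label{sec:setup}
Call a random vector $c$ \emph{$\sigma$-smooth} if, for every fixed $v$, the total
variation distance between $c$ and $c+v$ is at most $\norm v/\sigma$. A Gaussian
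vector with any mean and covariance $\sigma^2I$ is $\sigma$-smooth. So is a
uniform point of a cube of side $\sigma\sqrt m$ in $\R^m$. We study
\begin{equation}\label{pert}
\min\ \psi_c(x):=\psi(x)-\ip cx\quad\text{subject to}\quad
g(x):=\sum_{i\in I}p(|x_i|)\le\eta,
\end{equation}
where $\eta>0$ and $I\subseteq\{1,\dots,d\}$ is the set of $q=|I|$ penalized
coordinates. The algorithm has access to $\psi_c$, not to $\psi$ and $c$
separately.

\begin{assumption}\label{ass}
The following hold for an integer $K\ge\max\{d,10\}$.
\begin{enumerate}
\item $\nabla\psi$ and $\nabla^2\psi$ are $K$-Lipschitz,
$\norm{\nabla\psi(0)}\le K$, and $\psi(x)\ge\psi(0)-K+\norm x^2/K$ for feasible $x$.
\item $p$ is concave and nondecreasing on $[0,\infty)$, with $p(0)=0$,
$\lambda:=p'(0)\le K$ and $K$-Lipschitz derivative. There is a set $\Theta\ni0$ of
at most three breakpoints such that $p''$ is $K$-Lipschitz on each interval of
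$[0,\infty)\setminus\Theta$.
\item Every feasible $x$ with $g(x)\ge\eta-1/K$ has a \emph{pivot}: an index
$i\in I$ with $\dist(|x_i|,\Theta)\ge1/K$ and $p'(|x_i|)\ge1/(K(1+|x_i|))$.
\item $c$ is $\sigma$-smooth with $1/K\le\sigma\le1$, and $\E\norm c^2\le K^2$.
\end{enumerate}
\end{assumption}

Part 1 holds, for example, for the squared or logistic loss with a small ridge
term. Part 3 is a quantitative constraint qualification. It excludes only the
neighborhoods of finitely many levels.

\begin{prop}\label{prop:pen}
Fix any of the six penalties in \cite[Table 2]{bdlw} (MCP, SCAD, Exp, Log and the
two $\ell_p$ families), normalized by $p(0)=0$. Let $\kappa>0$ be the distance from
$\eta$ to the set of sums of at most $d$ finite numbers from
$p(\Theta)\cup\{\sup p\}$. Then parts 2 and 3 hold with $K$ polynomial in $d$ and
$1/\kappa$.
\end{prop}

For MCP, the levels with $\kappa=0$ are multiples of $\sup p$. The constraint
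qualification is known to fail at such levels \cite[Appendix B]{bdlw}.

\medskip\noindent{\bf Notations}\hspace{1em}
The norm $\norm\cdot$ is Euclidean and $a_+=\max\{a,0\}$. We write
$g(x)=\lambda\norm{x_I}_1-h(x)$, where $h$ is convex with $K$-Lipschitz gradient,
and $\partial g=\lambda\,\partial\norm{x_I}_1-\nabla h$. An \emph{operation} is an
arithmetic step, a random draw, an evaluation of $\psi_c$, $p$ or their first two
derivatives, or a symmetric eigendecomposition of order at most $d$.

\medskip\noindent{\bf The KKT condition}\hspace{1em}
A triple $z=(x,y,w)$ is \emph{$\eps_0$-KKT for $c$} if
\begin{equation}\label{kkt}
\begin{gathered}
g(x)\le\eta,\qquad y\ge0,\qquad w\in y\,\partial g(x),\\
\norm{\nabla\psi(x)-c+w}\le\eps_0,\qquad \min\{y,\eta-g(x)\}\le\eps_0 .
\end{gathered}
\end{equation}
This is only an intermediate notion for us. Our goal is a point $x^*$ such that
$\psi_c(x)>\psi_c(x^*)$ for all feasible $x\ne x^*$ near $x^*$.

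\section{A drifting objective algorithm}\label{sec:alg}
We describe the method in general form. Let $\mathcal X$ be a feasible set, let
$F:\mathcal X\to\R$ and $\phi:\mathcal X\to\R^m$, and put
\[
F_c(x)=F(x)-\ip c{\phi(x)},
\]
where $c$ is $\sigma$-smooth and integrable. Two deterministic subroutines are
supplied. \textsc{Improve}$(c,x)$ returns a feasible point whose value under $F_c$
is at most $F_c(x)$. \textsc{Probe}$(c,x)$ returns a finite, possibly empty, set of
feasible points.

\begin{algorithm}[h]
\caption{Drifting objective method}\label{alg}
\begin{algorithmic}[1]
\STATE {\bf Input:} $\hat x\in\mathcal X$, $\delta\in(0,1/2]$, integer $T\ge1$.
Set $\tau=\delta^2\sigma^2/(2mT)$ and $P=\{\hat x\}$.
\STATE Draw $t$ uniformly from $\{T+1,\dots,2T\}$, and independent
$\xi^1,\dots,\xi^t\sim N(0,\tau I_m)$.
\FOR{$j=0$ {\bf to} $t$}
\STATE $c^j=c-(\xi^{j+1}+\dots+\xi^t)$;
\STATE $x^j=\textsc{Improve}(c^j,x)$, where $x$ minimizes $F_{c^j}$ over $P$;
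\STATE add $x^j$ and \textsc{Probe}$(c^j,x^j)$ to $P$, and call the result $P^j$.
\ENDFOR
\STATE {\bf Return} $x^t$.
\end{algorithmic}
\end{algorithm}

Every iterate is feasible, and $c^t=c$. Since $F_{c^j}=F_c+\ip{c-c^j}{\phi}$, the
method never needs $c$ itself.

\medskip\noindent{\bf Stability at a typical time}

For the analysis we use a \emph{reference run}. In it, $c^0$ has the law of $c$,
$c^j=c^{j-1}+\xi^j$ for $j\le3T$, and $t,c^0,\xi^1,\dots,\xi^{3T}$ are independent.
Lines 5 and 6 are executed for $j=0,\dots,3T$. Let $W_0\sim N(0,\sigma^2I_m/m)$ be
independent of $c$, fix a finite number
\[
\Delta\ge\E F_c(\hat x)-\E\inf_{\mathcal X}F_{c+W_0},\qquad\text{and put}\qquad
B=\frac{2m\Delta}{\delta^3\sigma^2}=\frac{\Delta}{\delta T\tau}.
\]
The number $B$ does not depend on $T$.

\begin{thm}\label{thm:drift}
Let $1\le\ell\le T$ and $0\le a\le T$ be integers, and let $s=\sqrt{\ell\tau}$.
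\begin{enumerate}
\item[(a)] The laws of $(t,c^0,\dots,c^t)$ in Algorithm~\ref{alg} and in the
reference run are within total variation distance $\delta$.
\item[(b)] In the reference run, put $u=t-a$ and $G(x)=F_{c^u}(x)-F_{c^u}(x^u)$.
With probability at least $1-\delta$, every $x\in P^u$ satisfies
\begin{equation}\label{growth}
G(x)\ge-Bs^2,\qquad
G(x)_+\ge\frac{s}{\sqrt{2\pi}}\norm{\phi(x)-\phi(x^u)}-Bs^2 .
\end{equation}
\item[(c)] In the reference run, $\norm{\phi(x^t)-\phi(x^{t-\ell})}\le6Bs$ with
probability at least $1-2\delta$.
\end{enumerate}
\end{thm}

By (b), a point of $P^u$ at distance $12Bs$ from $x^u$, measured through $\phi$, is
worse by at least $Bs^2$. This is quadratic growth with a modulus of order $1/B$,
at whatever scale we choose. It holds against every point that the subroutines
produce, and it needs no regularity of $F$.

\medskip\noindent{\bf Exact local minimizers under sparsity constraints}

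\begin{thm}\label{thm:main}
Under Assumption~\ref{ass}, the parameters and subroutines of Algorithm~\ref{alg}
can be chosen so that the following holds with probability at least $1-1/K$ over
$c$ and the algorithm's own randomness.
\begin{enumerate}
\item The algorithm stops after $K^{O(\log(q+2))}$ operations.
\item Problem \eqref{pert} has a strict local minimizer $x^*$ with the same zeros
and signs on $I$ as $x^t$. It satisfies strict complementarity, and its reduced
Hessian has smallest eigenvalue at least $K^{-O(1)}$.
\item For every $\eps<1/4$, Newton's method started from the output comes within
distance $\eps$ of $x^*$ in $O(\log\log(1/\eps))$ steps.
\end{enumerate}
\end{thm}

Here the reduced Hessian is the Hessian of the Lagrangian on the tangent space of
the active constraints, including those that fix coordinates at zero. The failure
probability can be reduced by enlarging $K$.

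The proof uses Theorem~\ref{thm:drift} twice. Probes along directions of least
curvature show that the reduced Hessian is positive definite. The remaining
difficulty is that coordinates may lie almost exactly at a kink of the problem.
Part (c) confines the iterates to a small ball, and a volume argument in that ball
halves the number of such coordinates when the scale shrinks by a polynomial
factor. After $O(\log(q+2))$ scales none is left. Taking $I=\emptyset$ and
$\eta=1$ removes the constraint and gives the following.

\begin{corollary}
Let $\psi$ and $c$ satisfy parts 1 and 4 of Assumption~\ref{ass} on $\R^d$. With
probability at least $1-1/K$, a local minimizer $x^*$ of $\psi_c$ with
$\nabla^2\psi(x^*)\succeq K^{-O(1)}I$ can be computed to accuracy $\eps$ in
$K^{O(1)}(1+\log\log(1/\eps))$ operations.
\end{corollary}

\section{Discrete local search}\label{sec:discrete}
When neighboring solutions are well separated, one scale suffices. In best subset
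selection, the noise in the responses already provides the perturbation. Call a
set $S$ of $k$ columns \emph{swap-optimal} if no exchange of one column reduces
the residual sum of squares.

\begin{thm}\label{thm:subset}
Let $A\in\R^{n\times d}$ have unit columns, let $1\le k\le d/2$, and suppose that
$\norm{Av}\ge\nu\norm v$ for all $2k$-sparse $v$, where $\nu>0$. Let
$b\sim N(b^\circ,\sigma^2I_n)$, with arbitrary $b^\circ$. With
\[
T=O\!\left(\frac{nd^2\,(n+\norm{b^\circ}^2/\sigma^2)^2}{\nu^4\delta^6}\right),
\]
Algorithm~\ref{alg} returns an exactly swap-optimal set with probability at least
$1-3\delta$. Each iteration solves $O(kd)$ least squares problems.
\end{thm}

The argument does not depend on sparsity. A \emph{binary linear local search
problem} has a finite set $\mathcal X$ with a neighborhood structure, a map
$\phi:\mathcal X\to\{0,1\}^m$, and the goal of locally maximizing $\ip c{\phi(x)}$.
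It comes with an \emph{improvement oracle} that, for any $c\in\R^m$ and any $x$,
returns a strictly better neighbor or reports that none exists.

\begin{thm}\label{thm:pls}
Consider any such problem with $\sigma$-smooth $c$, and let
$\Delta\ge\E\norm c_1+\sigma\sqrt m$. With
$T=\lceil16m\Delta^2/(\delta^4\sigma^2)\rceil$, Algorithm~\ref{alg} makes at most
$2T+1$ oracle calls. It returns an exact local optimum with probability at least
$1-2\delta$.
\end{thm}

For example, take any graph with $m$ edges and weights in $[-1,1]$, and add
independent $N(0,\sigma^2)$ noise with $\sigma\le1$. Then a locally maximum cut is
found with $O(m^3\sigma^{-2}\delta^{-4})$ oracle calls. The theorem also covers any
fixed number of simultaneous flips, $k$-opt for the traveling salesman problem,
and pure Nash equilibria of network coordination games and explicitly given
congestion games. In the games, the potential is linear in the payoff or delay
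entries, with coefficients in $\{0,1\}$. Local optimality can be checked, so
repeating with $\delta=1/4,1/8,\dots$ gives an algorithm that never errs and whose
running time has a polynomial tail bound.

\section{Conclusion}
Random noise in the linear term changes the complexity of local optimization. It
replaces a polynomial dependence on $1/\eps$ by a doubly logarithmic one, and
approximate stationarity by strict local minimality. The main question left open
is whether the exponent $\log(q+2)$ in Theorem~\ref{thm:main} can be replaced by a
constant. Our exponents are not optimized, and we have not tested the method
numerically.

\section*{Broader Impact}
This work is theoretical. Exact local minimizers are the objects about which much
of the theory of concave penalties is stated, and our results show that one can be
computed for typical data. Which local minimizer is found, and how accurate it is
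statistically, are separate questions.

\appendix
\section{Proof of Theorem \ref{thm:drift}}
(a) The vector $(t,\xi^1,\dots,\xi^t)$ has the same law in both runs. Given this
vector, $c^0$ is distributed as $c-\sum_{j\le t}\xi^j$ in the algorithm and as $c$
in the reference run. The distance is therefore at most
$\E\norm{\sum_{j\le t}\xi^j}/\sigma\le\sqrt{2T\tau m}/\sigma=\delta$.

(b) We work in the reference run. Put $V_j=F_{c^j}(x^j)$, so that
$\inf F_{c^j}\le V_j\le F_{c^j}(\hat x)$. The function $c\mapsto\inf F_c$ is
concave and $3T\tau\le\sigma^2/m$. Jensen's inequality therefore gives
$\E\inf F_{c^j}\ge\E\inf F_{c+W_0}$ for all $j\le 3T$. Hence $V_j$ is integrable,
and $v_j=\E V_j$ satisfies $v_0-v_{3T}\le\Delta$.

Let $\E_j$ denote expectation given $c^0,\dots,c^j$, and put
$D_j=V_j-\E_jV_{j+\ell}$. Fix $x\in P^j$ and write
\[
G=F_{c^j}(x)-V_j,\qquad \omega=\phi(x)-\phi(x^j),\qquad W=c^{j+\ell}-c^j.
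\]
Both $x$ and $x^j$ are candidates in step $j+\ell$, so
\[
V_{j+\ell}\le\min\{F_{c^{j+\ell}}(x^j),F_{c^{j+\ell}}(x)\}
=V_j-\ip W{\phi(x^j)}-(\ip W\omega-G)_+ .
\]
The increment $W\sim N(0,s^2I)$ is independent of the past. With
$\zeta\sim N(0,1)$, we obtain
\begin{equation}\label{drop}
D_j\ge\E_\zeta\,(s\norm\omega\zeta-G)_+
\ge\max\Big\{0,\ -G,\ \frac{s\norm\omega}{\sqrt{2\pi}}-G_+\Big\}.
\end{equation}
The same argument with $\ell=1$ shows that $v_j$ is nonincreasing. In the next sum
each difference $v_j-v_{j+1}$ is counted at most $\ell$ times, so
\begin{equation}\label{budget}
\E D_{t-a}=\frac1T\sum_{j=T+1}^{2T}(v_{j-a}-v_{j-a+\ell})\le\frac{\ell\Delta}T
=\delta Bs^2 .
\end{equation}
By Markov's inequality, $D_{t-a}\le Bs^2$ with probability at least $1-\delta$.
Then \eqref{drop} gives \eqref{growth} for all $x\in P^{t-a}$ at once.

(c) The gap $G=F_{c^t}(x^{t-\ell})-V_t$ is nonnegative, because $x^{t-\ell}$ is a
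candidate in step $t$. Its expectation is $\E D_{t-\ell}$. By \eqref{budget},
$G\le Bs^2$ with probability at least $1-\delta$. Together with (b) for $a=0$,
this bounds the distance by $2\sqrt{2\pi}Bs\le6Bs$. \qed

\section{Proof of Theorem \ref{thm:main}}
\subsection{Parameters}
Write $f\lesssim f'$, or $f=O_K(f')$, if $\norm f\le K^Cf'$ for an absolute
constant $C$. We use two absolute integer constants $\alpha$ and $\beta$. We fix
$\alpha$ in Section~\ref{sec:margins}, and then take $\beta$ sufficiently large.
The exponents $C$ depend on neither.

Run Algorithm~\ref{alg} on the feasible set of \eqref{pert} with $F=\psi$,
$\phi(x)=x$, $\hat x=0$ and $\delta=K^{-3}$. Part 1 of Assumption~\ref{ass} gives
$\psi(0)-\inf\psi_c\le K+K\norm c^2/4$. We may thus take $\Delta=K^4$, and then
$1\le B\lesssim1$. Put $J=2+\lfloor\log_2(q+1)\rfloor$. For each \emph{scale}
$k=1,\dots,J$, put
\[
\ell_k=K^{2(\alpha+\beta+1)(J-k)},\qquad s_k=\sqrt{\ell_k\tau},\qquad
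r_k=K^\alpha s_k,\qquad \gamma_k=K^{-\beta}s_k .
\]
Finally, let $T=K^{2\beta}\ell_1$ and $\eps_0=\gamma_J$. Then
\begin{equation}\label{scales}
s_k\le K^{-\beta},\qquad 2r_{k+1}\le\gamma_k,\qquad
T,\ 1/\eps_0\le K^{O(J)} .
\end{equation}
For large $\beta$ we have $r_k<1/K$. We omit the subscript $k$ when the scale is
fixed. Call $c$ \emph{bounded} if $\norm c\le K^3$. For bounded $c$, every feasible
$x$ with $\psi_c(x)\le\psi(0)$ satisfies $x\lesssim1$. The derivative of $p$ at a
pivot of such an $x$ is then at least $K^{-O(1)}$.

\subsection{The subroutine \textsc{Improve}}
Following \cite{bdlw}, let
$g_x(u)=\lambda\norm{u_I}_1-h(x)-\ip{\nabla h(x)}{u-x}$. This function is convex,
and $0\le g_x(u)-g(u)\le\frac K2\norm{u-x}^2$. Iterate
\[
x^+=\operatorname*{argmin}_u\Big\{Q(u):=\ip{\nabla\psi_c(x)}{u-x}
+\tfrac K2\norm{u-x}^2\ :\ g_x(u)\le\eta\Big\}.
\]
This is a projection onto a set defined by an $\ell_1$ norm plus a linear function.
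The point $x^+$ and its multiplier $y$ are computable exactly in $O(d\log d)$
operations \cite[Appendix D]{bdlw}. Let $\zeta\in\partial\norm{x^+_I}_1$ be the
subgradient in its optimality condition, and put $w=y(\lambda\zeta-\nabla h(x^+))$.
Stop when $(x^+,y,w)$ is $\eps_0$-KKT.

\begin{lem}\label{lem:improve}
Let $c$ be bounded, and start from a feasible $x$ with $\psi_c(x)\le\psi(0)$. Then
\textsc{Improve} does not increase $\psi_c$, stops after $O_K(\eps_0^{-2})$
iterations, and returns a triple of norm $O_K(1)$.
\end{lem}
\begin{proof}
The point $x^+$ is feasible because $g\le g_x$. Since $g_x(x)\le\eta$, smoothness
and the strong convexity of $Q$ give
\[
\psi_c(x^+)-\psi_c(x)\le Q(x^+)\le-\tfrac K2\norm{x^+-x}^2 .
\]
The origin is a Slater point. Indeed, by part 3 of Assumption~\ref{ass},
\[
\eta-g_x(0)=\eta-g(x)+\sum_{i\in I}p'(|x_i|)|x_i|\ge\frac1{2K^2}.
\]
Hence $y\le2K^2(Q(0)-Q(x^+))\lesssim1$. The optimality conditions now give
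\[
\norm{\nabla\psi_c(x^+)+w}\le(2+y)K\norm{x^+-x},\qquad
y(\eta-g(x^+))\le\tfrac{yK}2\norm{x^+-x}^2 .
\]
So \eqref{kkt} holds once $\norm{x^+-x}\le K^{-C}\eps_0$. The total decrease of
$\psi_c$ is $O_K(1)$, which bounds the number of iterations.
\end{proof}
For unbounded $c$ the same argument shows termination, with larger constants. We
write $z^j$ for the triple returned in step $j$.

\begin{lem}\label{lem:dist}
Let $z,z'$ be triples returned for bounded $c,c'$. Suppose that
$\norm{x-x'}\le6Bs$ and $\norm{c-c'}\le K^2s$. Then
$\norm{z-z'}\le K^{\alpha_0}s$ for an absolute constant $\alpha_0$.
\end{lem}
\begin{proof}
Since $\eps_0\le s$, \eqref{kkt} gives $w-w'\lesssim s$. If $y,y'\le\eps_0$, we are
done. Otherwise, say $y>\eps_0$. Then $\eta-g(x)\le\eps_0$, so $x$ has a pivot $i$.
As $s\le K^{-\beta}$, we also have $x_i'\ne0$ and $p'(|x_i'|)\ge K^{-O(1)}$. The
formulas $y=|w_i|/p'(|x_i|)$ and $y'=|w_i'|/p'(|x_i'|)$ give $y-y'\lesssim s$.
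\end{proof}
We enlarge $\alpha_0$ so that $K^{\alpha_0}\ge24B$.

\subsection{Margins and the subroutine \textsc{Probe}}\label{sec:margins}
The \emph{margins} of a triple measure its distance from the kinks of the problem:
\[
m_i(z)=\dist(|x_i|,\Theta)+\big(y\,p'(|x_i|)-|w_i|\big)\quad(i\in I),\qquad
m_0(z)=y+\eta-g(x).
\]
The two terms of $m_i$ are nonnegative. The first vanishes when $x_i=0$, and the
second vanishes when $x_i\ne0$. Let $N(z,r)$ be the number of $i\in I\cup\{0\}$ with
$m_i(z)\le r$.

On triples of norm $O_K(1)$, these two terms, as well as $y$ and $g(x)$, are
$O_K(1)$-Lipschitz. \emph{Choose $\alpha$ so that each of them changes by at most
$r/4$ when $z$ moves by at most $K^{\alpha_0}s$.} Each margin then changes by at
most $r/2$.

Given a triple $z$ and a scale, partition the coordinates into
\[
M=\{i\in I:m_i\le r\},\qquad Z=\{i\in I:x_i=0,\ m_i>r\},\qquad
S=\{1,\dots,d\}\setminus(M\cup Z).
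\]
Call $z$ \emph{tight} if $\eta-g(x)\le r$. In that case $S$ contains a pivot, so
$\norm{\nabla_Sg(x)}\ge K^{-O(1)}$. Define
\[
\cT=\begin{cases}\{v\in\R^S:\ip{\nabla_Sg(x)}v=0\}&\text{if $z$ is tight},\\
\R^S&\text{otherwise},\end{cases}
\qquad H=\nabla^2_{SS}\psi(x)+y\nabla^2_{SS}g(x).
\]
Call $z$ \emph{curved} at this scale if $v^\top Hv\ge\norm v^2/(100B)$ for all
$v\in\cT$.

For each scale with $\cT\ne\{0\}$, \textsc{Probe} forms one point $x'$. Let $v$ be a
unit vector minimizing $v^\top Hv$ over $\cT$, and let $\rho=12Bs$. If $z$ is not
tight, take $x'=x+\rho v$, which is feasible by the choice of $\alpha$. If $z$ is
tight, then $g(x+\rho v)-g(x)\lesssim\rho^2$. Bisection in a pivot coordinate $i$
then finds $x'=x+\rho v+O_K(\rho^2)e_i$ with $g(x)-\rho^3\le g(x')\le g(x)$. These
constructions succeed when $c$ is bounded. If one fails, that probe is omitted.

\begin{lem}\label{lem:curved}
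If $c^u$ is bounded and \eqref{growth} holds with $s=s_k$, then $z^u$ is curved at
scale $k$.
\end{lem}
\begin{proof}
We may assume $\cT\ne\{0\}$. Let $\mu=v^\top Hv$, and let $x'$ be the probe at
$x=x^u$. The segment $[x,x']$ changes only coordinates in $S$ and crosses no
breakpoint. Taylor's formula for $\psi_{c^u}+yg$ bounds the increase of this
function by $\mu\rho^2/2+O_K(\eps_0\rho+\rho^3)$. The term $y|g(x')-g(x)|$ is
$O_K(\rho^3)$ in the tight case. Otherwise $y\le\eps_0$, and it is
$O_K(\eps_0\rho)$. Thus
\[
G(x')\le\mu\rho^2/2+O_K(\eps_0\rho+\rho^3).
\]
On the other hand, $\norm{x'-x}\ge\rho/2=6Bs$, so \eqref{growth} gives
$G(x')\ge Bs^2=\rho^2/(144B)$. Both $\rho$ and $\eps_0/\rho$ are
$O_K(K^{-\beta})$. Hence $\mu\ge1/(100B)$ for large $\beta$.
\end{proof}

\subsection{Halving the number of small margins}
\begin{lem}\label{lem:halve}
Fix a scale. Let $\bar z$ be a curved triple returned for a bounded $\bar c$. Let
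$\mathcal A$ be the set of $W\in\R^d$ for which some $\eps_0$-KKT triple $z$ for
$\bar c+W$ satisfies
\[
\norm{z-\bar z}\le K^{\alpha_0}s\qquad\text{and}\qquad
N(z,\gamma)>\tfrac12N(\bar z,r).
\]
Then $\mathcal A$ has measure at most $\delta$ under $N(0,s^2I)$.
\end{lem}
\begin{proof}
The set $\mathcal A$ is compact, being a projection of a compact set. Let
$M,Z,S,\cT,H$ and tightness refer to $\bar z$. By the choice of $\alpha$, every $z$
as in the statement has the following properties.
\begin{itemize}
\item $x_Z=0$, and the coordinates in $S$ lie in the same smooth pieces as in
$\bar x$.
\item If $\bar z$ is not tight, then $y\le\eps_0$.
\item If $m_i(z)\le\gamma$, then $m_i(\bar z)\le r$.
\end{itemize}
Let $E$ be the span of $\{e_i:i\in M\}$ and, if $\bar z$ is tight, of
$\nabla_Sg(\bar x)$. Put $e=\dim E$, and note that $E\perp\cT$. We have
$e\le N(\bar z,r)+1$. Therefore $z$ has at least $\max\{1,e/2\}$ margins that are
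at most $\gamma$.

\emph{Step 1: there are few labels.} Associate with $z$ the $e$ pairs
$(x_i,w_i)$ for $i\in M$ and, if $\bar z$ is tight, $(y,\eta-g(x))$. The
\emph{label} of $z$ lists the cells containing these pairs in a planar grid of mesh
$\gamma$. Each pair ranges over a disc of radius $O_K(s)$.

The pair $(y,\eta-g(x))$ is within $\eps_0\le\gamma$ of the two axes. It therefore
has $O_K(s/\gamma)$ possible cells, and only $O(1)$ if $m_0\le\gamma$. Its cell
determines $y$ up to $\gamma$. If $\bar z$ is not tight, we already know
$y\le\gamma$.

Given $y$ up to $\gamma$, the pair $(x_i,w_i)$ is within $O_K(\gamma)$ of a fixed
curve, the graph of $y\,\partial p(|\cdot|)$. This curve consists of a vertical
segment and two $O_K(1)$-Lipschitz graphs, so the pair has $O_K(s/\gamma)$ possible
cells. If $m_i\le\gamma$, then either $x_i\neq0$ and $|x_i|$ is within $\gamma$ of
$\Theta$, or $x_i=0$ and $|w_i|$ is within $\gamma$ of $y\lambda$. Only $O_K(1)$
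cells are then possible.

There are at most $2^e$ choices of which margins are at most $\gamma$. The number
of labels is thus at most
\begin{equation}\label{labels}
K^{Ce}(s/\gamma)^{e/2}.
\end{equation}

\emph{Step 2: a label nearly determines the $E$-component of $W$.} Let $(z,W)$ and
$(z',W')$ have the same label, with $W-W'\in E$. Put $\omega=x-x'$. Then
$\omega_Z=0$, while $\omega_M$, $(w-w')_M$ and $y-y'$ are $O_K(\gamma)$. Subtract the
two stationarity conditions on $S$. The Hessians are Lipschitz there and
$z,z'$ are within $O_K(s)$ of $\bar z$, so
\begin{equation}\label{linear}
H\omega_S=(W-W')_S+O_K(\gamma+s\norm\omega).
\end{equation}
If $\bar z$ is tight, then $|g(x)-g(x')|\le\gamma$, and hence
$\ip{\nabla_Sg(\bar x)}{\omega_S}\lesssim\gamma+s\norm\omega$. So in either case the
component of $\omega$ orthogonal to $\cT$ is $O_K(\gamma+s\norm\omega)$.

Now project \eqref{linear} onto $\cT$. This removes $W-W'$. Since $\bar z$ is
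curved, the component of $\omega$ in $\cT$ obeys the same bound. Thus
$\omega\lesssim\gamma+s\norm\omega$. As $s\le K^{-\beta}$, we conclude that
$\omega\lesssim\gamma$. The vector $W-W'$ is supported on $S\cup M$, and
stationarity on these coordinates gives $W-W'\lesssim\gamma$.

\emph{Step 3: volume.} Fix the component of $W$ orthogonal to $E$. By Step 2, the
corresponding section of $\mathcal A$ is covered by one cube of side $K^C\gamma$ for
each label. The Gaussian density on $E$ is at most $s^{-e}$. By \eqref{labels},
the section has measure at most
\[
K^{C'e}(\gamma/s)^{e/2}=K^{(C'-\beta/2)e}\le\delta
\]
for large $\beta$. Fubini's theorem completes the proof.
\end{proof}

\subsection{Completing the proof}
Consider the reference run, and put $u_k=t-\ell_k$. By Doob's inequality,
$\E\max_j\norm{c^j}^2\le2K^2+8\sigma^2$. So all $c^j$ are bounded except with
probability $\delta$. For each $k<J$, we also require the following events.
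\begin{itemize}
\item Inequality \eqref{growth} holds at time $u_k$ with $s=s_k$. This fails with
probability at most $\delta$. By Lemma~\ref{lem:curved}, $z^{u_k}$ is then curved at
scale $k$.
\item We have $\norm{x^t-x^{u_k}}\le6Bs_k$ and $\norm{c^t-c^{u_k}}\le K^2s_k$. By
Theorem~\ref{thm:drift}(c) and Markov's inequality, this fails with probability at
most $3\delta$.
\item If $c^{u_k}$ is bounded and $z^{u_k}$ is curved, then $c^t-c^{u_k}$ is outside
the set $\mathcal A$ built from $\bar z=z^{u_k}$. Given $t$ and the walk up to time
$u_k$, this increment is $N(0,s_k^2I)$. So by Lemma~\ref{lem:halve} this fails with
probability at most $\delta$.
\end{itemize}
Finally, we require \eqref{growth} at time $t$ with $s=s_J$. All these events
depend only on $(t,c^0,\dots,c^t)$. By Theorem~\ref{thm:drift}(a), they hold together
in the actual run with probability at least $1-5J\delta\ge1-1/K$. Assume that they
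do. Part 1 of the theorem follows from \eqref{scales} and Lemma~\ref{lem:improve}.

By Lemma~\ref{lem:dist}, $\norm{z^t-z^{u_k}}\le K^{\alpha_0}s_k$. Using
\eqref{scales}, the definition of $\mathcal A$ and the choice of $\alpha$, we get
\[
N(z^t,2r_{k+1})\le N(z^t,\gamma_k)\le\tfrac12N(z^{u_k},r_k)
\le\tfrac12N(z^t,2r_k).
\]
Therefore $N(z^t,2r_J)\le(q+1)2^{1-J}<1$. Write $z=z^t$ and $r=r_J$. This triple is
$\eps_0$-KKT for the given $c$, it is curved at scale $J$, and all its margins
exceed $2r$. In particular, $M=\emptyset$.

If $z$ is tight, then $y>r$, and so $\eta-g(x)\le\eps_0$. Keep $x_Z=0$ and consider
the system
\[
\Phi(x_S,y)=\big(\nabla_S\psi_c(x)+y\nabla_Sg(x),\ g(x)-\eta\big)=0 .
\]
If $z$ is not tight, then $y\le\eps_0$. A zero coordinate in $I$ would have margin
at most $\lambda\eps_0<r$, so $Z=\emptyset$. In this case take $\Phi=\nabla\psi_c$
and $y^*=0$.

In both cases $\Phi\lesssim\eps_0$ at the starting point, and $\Phi'$ is
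$O_K(1)$-Lipschitz within distance $r$. Also $(\Phi')^{-1}\lesssim1$ at the
starting point, because $z$ is curved and, in the tight case,
$\norm{\nabla_Sg}\ge K^{-O(1)}$.

We use the Newton--Kantorovich theorem \cite{or} in the following form. Suppose
that $\norm\Phi\le f$ and $\norm{(\Phi')^{-1}}\le b$ at the starting point, that
$\Phi'$ is $\Lambda$-Lipschitz within distance $r$, and that $4b^2\Lambda f\le1$ and
$2bf\le r$. Then $\Phi$ has a zero within distance $2bf$, and the $n$-th Newton
iterate is within $4bf\,2^{-2^n}$ of it. Since $\eps_0=K^{-\alpha-\beta}r$, these
conditions hold for large $\beta$. This gives a zero $x^*$, with multiplier $y^*$,
and proves part 3.

Put $w^*=c-\nabla\psi(x^*)$. The triple $(x^*,y^*,w^*)$ is within $O_K(\eps_0)$ of
$z$. Hence $x^*$ is feasible and has the same zeros and signs on $I$ as $x$. We have
$y^*\lambda-|w_i^*|\ge r$ on $Z$. Moreover, $y^*>0$ in the tight case and
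$g(x^*)<\eta$ otherwise. This is strict complementarity. By continuity, the Hessian
$H^*$ at $x^*$ is at least $1/(200B)$ on the corresponding tangent space.

It remains to check local minimality. In the case that is not tight, $x^*$ is an
interior critical point with positive definite Hessian. In the tight case, let
$x'=x^*+\omega$ be feasible and put $\varsigma=\eta-g(x')\ge0$. Expanding
$\psi_c+y^*g$ at $x^*$ gives, as $\omega\to0$,
\[
\psi_c(x')-\psi_c(x^*)\ge\tfrac12\omega_S^\top H^*\omega_S
+\big(r-O(\norm\omega)\big)\norm{\omega_Z}_1+y^*\varsigma-O(\norm\omega^3).
\]
The component of $\omega_S$ normal to the tangent space is
$O(\norm{\omega_Z}_1+\varsigma+\norm\omega^2)$. Its contribution to the quadratic form
is absorbed by the two linear terms and the cubic remainder. The right side is
therefore at least a positive multiple of $\norm\omega^2$ for small $\omega$. This
proves part 2. \qed

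\section{Proofs for Section \ref{sec:discrete}}
In both proofs we apply Theorem~\ref{thm:drift}(a) and (b) with $\ell=1$ and $a=0$.
Thus \eqref{growth} holds at the output, with $c^t=c$ and $s=\sqrt\tau$, except with
probability $2\delta$.

\subsection{Proof of Theorem \ref{thm:subset}}
Let $\mathcal X$ consist of the pairs $(S,x)$ with $|S|=k$ and
$\operatorname{supp}x\subseteq S$. Take $F=\frac12\norm{Ax}^2$, $\phi=Ax$ and $c=b$, so
that $F_b=\frac12\norm{b-Ax}^2-\frac12\norm b^2$. Start from $x=0$ and any $S$.
\textsc{Improve} refits least squares on $S$. \textsc{Probe} returns the best
refitted swap. We may take $\Delta=\frac12(\norm{b^\circ}^2+(n+1)\sigma^2)$, so that
\[
B=n\big(\norm{b^\circ}^2/\sigma^2+n+1\big)/\delta^3\ge1 .
\]
Put $\gamma=\delta\sigma\nu/d$ and $T=\lceil61d^2B^2/(n\nu^4)\rceil$. Then
$s<\nu\gamma/(11B)$.

Let $\Pi_S$ project onto the orthogonal complement of the columns in $S$. Choose a
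set $S_1$ of $k$ other columns. The vector $A_{S_1}^\top\Pi_Sb$ is Gaussian with
covariance at least $\sigma^2\nu^2I$. It lies in $[-\gamma,\gamma]^k$ with probability
at most $(\gamma/(\sigma\nu))^k=(\delta/d)^k$. Take a union bound over the at most
$d^k$ sets $S$. With probability at least $1-\delta$, every $S$ then has a column
$a_j$, $j\notin S$, for which $\chi=\ip{a_j}{\Pi_Sb}$ satisfies $|\chi|>\gamma$.

Let $(S,x)$ be the output. Suppose that $|x_i|\le\gamma/4$ for some $i\in S$.
Replacing $x$ by $x-x_ie_i+\chi e_j$ changes the residual sum of squares by
\[
-\chi^2+x_i^2-2x_i\chi\ip{a_i}{a_j}\le-\tfrac7{16}\chi^2 .
\]
The probe would then have $G\le-7\gamma^2/32<-Bs^2$, contrary to \eqref{growth}.
Hence $|x_i|>\gamma/4$ for all $i\in S$.

The probe $x'$ sets one of these coordinates to zero, and $x-x'$ is $(k+1)$-sparse.
Thus $\norm{A(x-x')}\ge\nu\gamma/4$. Now \eqref{growth} gives
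\[
G(x')_+\ge s\Big(\frac{\nu\gamma}{4\sqrt{2\pi}}-Bs\Big)>0 .
\]
So even the best swap is strictly worse than the output. \qed

\subsection{Proof of Theorem \ref{thm:pls}}
Take $F=0$. Let \textsc{Improve} return its input, and let \textsc{Probe} return the
oracle's neighbor, if there is one. The stated $\Delta$ is admissible, since
$\phi\in\{0,1\}^m$ and $\E\norm{W_0}_1\le\sigma\sqrt m$. The choice of $T$ gives
$s\le1/(\sqrt8B)$.

Suppose that $x^t$ is not locally optimal. Then its probe $x$ has $G(x)<0$. In
particular $\phi(x)\ne\phi(x^t)$, so $\norm{\phi(x)-\phi(x^t)}\ge1$. Inequality
\eqref{growth} would give
\[
0\ge s\Big(\frac1{\sqrt{2\pi}}-\frac1{\sqrt8}\Big)>0,
\]
a contradiction. \qed

\section{Proof of Proposition \ref{prop:pen}}
Part 2 follows from the formulas for the penalties. We have
$\Theta=\{0,\theta\lambda\}$ for MCP, $\Theta=\{0,\lambda,\theta\lambda\}$ for SCAD, and
$\Theta=\{0\}$ for the others.

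For part 3, let $\eta-\kappa/2\le g(x)\le\eta$. Some $p(|x_i|)$ is at distance at least
$\kappa/(2d)$ from $p(\Theta)\cup\{\sup p\}$, since otherwise $\eta$ would be closer
than $\kappa$ to one of the stated sums. As $p$ is $\lambda$-Lipschitz,
$\dist(|x_i|,\Theta)\ge\kappa/(2d\lambda)$.

It remains to bound $p'$ from below. The constants below depend only on the
parameters of the penalty.
\begin{itemize}
\item For MCP and SCAD, $p'$ is at least a constant times $\sqrt{\sup p-p}$.
\item For Exp, $p'=\lambda(\sup p-p)$.
\item For $p(u)=1-(1+\theta u)^{-a}$ with $a>0$, $p'=a\theta(\sup p-p)^{1+1/a}$.
\item For Log and for $p(u)=(u+u_0)^a-u_0^a$ with $0<a<1$, $p'(u)$ is at least a
constant times $1/(1+u)$.
\end{itemize}
In each case $i$ is a pivot for some $K$ polynomial in $d$ and $1/\kappa$. \qed

\end{document}
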